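\documentclass[12pt,letterpaper,bibliography=totoc]{scrartcl}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\usepackage[totalwidth=420pt,totalheight=590pt]{geometry}
\allowdisplaybreaks

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\calM}{\mathcal M}
\newcommand{\calX}{\mathcal X}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calT}{\mathcal T}
\newcommand{\bs}{\mathbf s}
\newcommand{\ta}{\mathsf a}
\newcommand{\tb}{\mathsf b}
\newcommand{\tc}{\mathsf c}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\dg}{^\circ}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CT}{\operatorname{CT}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
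\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Exact Asymptotics of the Moduli Spaces of Parabolic $\mathrm{SL}(3,\mathbb C)$-Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Hitchin metric on the end of the moduli space of parabolic
$\mathrm{SL}(3,\C)$-Higgs bundles on the three-punctured sphere, for all
full-flag weights and all complex residues. The metric is given exactly by
the integral equation of Gaiotto--Moore--Neitzke, with convergent wall
functions generated by wall-crossing from eight binomials. It is therefore
exponentially close to the semi-flat metric, even for nonzero residues. The
first two corrections are Bessel terms whose coefficients are the $E_6$
characters $\chi_{27}$ and $\chi_{78}+3$. For the family of ALG instantons
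studied by Cao, this gives the optimal decay rate and the leading term.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Solutions of Hitchin's equations on a Riemann surface form a moduli space
with a hyperk\"ahler $L^2$ metric \cite{Hit87}. The same holds on a
punctured curve, once weights and residues are prescribed
\cite{Sim90,Kon93,BB04}.

Over the locus of smooth spectral curves there is a second hyperk\"ahler
metric, the semi-flat metric, which is explicit. Gaiotto--Moore--Neitzke
proposed that the Hitchin metric is obtained from it by solving an integral
equation whose coefficients are BPS indices \cite{GMN10,GMN13}. In
increasing order of strength, their proposal predicts that the difference
decays exponentially, the rate of decay, the coefficient of each
exponential, and an exact formula.

After the work of Mazzeo--Swoboda--Weiss--Witt \cite{MSWW19}, exponential
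decay was established on compact curves by Dumas--Neitzke, Fredrickson and
Mochizuki \cite{DN19,Fre20,Moc23}. Fredrickson--Mazzeo--Swoboda--Weiss
treated the parabolic rank-two case, and reached the predicted rate for
strongly parabolic bundles on the four-punctured sphere \cite{FMSW22}. The
twistorial construction itself has been studied by Holdt \cite{Hol21} and
Fredrickson--Zimet \cite{FZ25}.

On the three-punctured sphere, Cao \cite[Theorem~1.3]{Cao26a} showed that a
one-parameter family of strongly parabolic rank-three moduli spaces consists
of ALG instantons of type $E_6$, which approach the flat model at an
unspecified exponential rate. In \cite{Cao26b} he treated all weights and
residues in types $E_6,E_7,E_8$ and, using the periods computed in
\cite{DFY26}, realized every ALG instanton of these types. The convergence
to the semi-flat metric proved there is polynomial in general, and
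exponential at an unspecified rate when the residues vanish. We prove the
exact formula in type $E_6$.

Let $D=\{0,1,\infty\}\subset\mathbb P^1$. At each $k\in D$ fix weights
$\alpha_{k,0}<\alpha_{k,1}<\alpha_{k,2}<\alpha_{k,0}+1$ and residue
eigenvalues $m_{k,j}\in\C$, each triple having sum zero. No genericity is
assumed. Let $\calM$ be the moduli space of stable parabolic
$\mathrm{SL}(3,\C)$-Higgs bundles with these data. Write $\omega_1$ and
$\Omega=\omega_2+\ii\omega_3$ for the forms of its Hitchin metric $g_{L^2}$.

Put $\omega=e^{2\pi\ii/3}$ and $\Lambda=\Z[\omega]$, with the skew pairing
$\langle1,\omega\rangle=1$. The cyclic triple cover of $\mathbb P^1$
branched over $D$ is $Y=\C_w/\Lambda$. Let $\lambda$ be the cube root of the
Hitchin map, scaled so that the eigenforms of the Higgs field are asymptotic
to $\omega^j\lambda\,dw$. Let $\widetilde\calM_R$ be the resulting triple
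cover of the end $|\lambda|>R$. The spectral periods are
$Z_\gamma=\lambda\gamma+O(|\gamma|/|\lambda|)$ for $\gamma\in\Lambda$. On
$$
 \calM_R^\sfl=\{|\lambda|>R\}\times\Hom(\Lambda,\R/2\pi\Z)
$$
we put
$\calX^\sfl_\gamma(\zeta)=\exp(Z_\gamma/\zeta+\ii\theta_\gamma+\zeta\bar Z_\gamma)$
for $\zeta\in\C^\times$. The group $\mu_3$ acts by
$(\lambda,\theta_\gamma)\mapsto(\omega\lambda,\theta_{\omega\gamma})$.

The weights and residues enter through the numbers
\begin{equation}\label{eq:eigen}
 \exp\bigl(-2\pi\ii(\alpha_{k,j}+\zeta^{-1}m_{k,j}-\zeta\bar m_{k,j})\bigr),
\end{equation}
which we call $a_j,b_j,c_j$ for $k=0,1,\infty$. They form a point
$\bs(\zeta)$ of the six-dimensional torus
$\mathbb T=\{\prod a_j=\prod b_j=\prod c_j=1\}$. For a character $\mu$ of
$\mathbb T$, define constants $Z_\mu$ and $\theta_\mu$ by
$\bs(\zeta)^\mu=\exp(Z_\mu/\zeta+\ii\theta_\mu+\zeta\bar Z_\mu)$. Put
$\ta=\sum a_j$ and $\ta^*=\sum a_j^{-1}$, and similarly for $b,c$.

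Our first result describes the coefficients of the integral equation. For
each primitive $\gamma\in\Lambda$, Section~\ref{sec:charts} constructs a
\emph{wall function}
$$
 f_\gamma(X;\bs)=1+\chi_\gamma(\bs)X+O(X^2),
$$
which does not depend on $\alpha$ or $m$.

\begin{thm}\label{thm:walls}
The coefficients of $f_\gamma$ are Laurent polynomials in $\bs$ over $\Z$.
There is a constant $C$ such that the coefficient of $\bs^\mu X^n$ in
$\log f_\gamma$ has modulus at most $C^{n|\gamma|}$ and vanishes unless
$|\mu|\le Cn|\gamma|$. Moreover $f_{\omega\gamma}=f_\gamma$,
$f_{-\gamma}(X;\bs)=f_\gamma(X;\bs^{-1})$, and
\begin{equation}\label{eq:characters}
 \begin{aligned}
 \chi_1&=\ta\tb^*+\tb\tc^*+\tc\ta^*,\\
 \chi_\gamma&=\ta\ta^*+\tb\tb^*+\tc\tc^*+\ta\tb\tc+\ta^*\tb^*\tc^*
 \qquad(|\gamma|=\sqrt3).
 \end{aligned}
\end{equation}
\end{thm}

These are the restrictions to $\mathrm{SL}(3)^3$ of the $E_6$ characters
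$\chi_{27}$ and $\chi_{78}+3$. The wall functions arise from eight explicit
binomials by Kontsevich--Soibelman factorization \cite{KS08}, and each
coefficient is computable in finitely many steps.

Our second result is the exact formula. Let $\ell_\gamma$ be the ray
$-\lambda\gamma\R_{>0}$, oriented outward. For functions $\calX_\gamma$ on
$\ell_\gamma$, indexed by primitive $\gamma$, put
$L_\gamma(\zeta)=\log f_\gamma(\calX_\gamma(\zeta);\bs(\zeta))$. Consider
the system
\begin{equation}\label{eq:tba}
 \calX_\delta(\zeta)=\calX_\delta^\sfl(\zeta)\exp\Bigl(
 \frac1{4\pi\ii}\sum_\gamma\langle\delta,\gamma\rangle
 \int_{\ell_\gamma}\frac{\zeta'+\zeta}{\zeta'-\zeta}\,
 L_\gamma(\zeta')\frac{d\zeta'}{\zeta'}\Bigr),
 \qquad\zeta\in\ell_\delta,
\end{equation}
and the moments
\begin{equation}\label{eq:moments}
 \Upsilon_\delta=\theta_\delta-\frac1{4\pi}\sum_\gamma
 \langle\delta,\gamma\rangle\int_{\ell_\gamma}L_\gamma\frac{d\zeta}{\zeta},
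 \qquad
 W_\delta=\bar Z_\delta+\frac1{2\pi\ii}\sum_\gamma
 \langle\delta,\gamma\rangle\int_{\ell_\gamma}L_\gamma\frac{d\zeta}{\zeta^2}.
\end{equation}

\begin{thm}\label{thm:main}
There is $R$, depending only on a bound for $|m|$, with the following
properties. At each point of $\calM_R^\sfl$, the system \eqref{eq:tba} has a
unique continuous solution $\calX_\gamma=\calX_\gamma^\sfl e^{v_\gamma}$
with $|v_\gamma|\le|\gamma|$. There is a $\mu_3$-equivariant diffeomorphism
$(\lambda,\theta):\widetilde\calM_R\to\calM_R^\sfl$ under which
\begin{equation}\label{eq:exact}
 \begin{aligned}
 \Omega&=2\ii\,(dZ_1\wedge d\Upsilon_\omega-dZ_\omega\wedge d\Upsilon_1),\\
 \omega_1&=d\Upsilon_1\wedge d\Upsilon_\omega
   -dZ_1\wedge dW_\omega+dZ_\omega\wedge dW_1.
 \end{aligned}
\end{equation}
\end{thm}

Write
$f_\gamma=\prod_{n,\mu}(1-(-1)^n\bs^\mu X^n)^{n\,\mathrm{DT}(n\gamma,\mu)}$.
For $m=0$, the system \eqref{eq:tba} is then the equation of \cite{GMN10}
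with indices $\mathrm{DT}$, up to the sign convention for the pairing. For
$m\ne0$ the same indices are used, and all flavor charges over $\gamma$ are
placed on the single ray $\ell_\gamma$.

The Riemann--Hilbert strategy of the proof is that of \cite{GMN10,GMN13}. We
carry it out with traces of monodromy along straight closed lines in $Y$.
These lines avoid the punctures, so the only estimate we need for harmonic
metrics is Mochizuki's local decoupling \cite{Moc16}. No gluing is involved.

Setting $\Upsilon=\theta$ and $W=\bar Z$ in \eqref{eq:exact} gives the
semi-flat forms $\Omega_\sfl$ and $\omega_\sfl$. Expanding the solution gives
the corrections to them.

\begin{thm}\label{thm:expansion}
After increasing $R$, there is a $\mu_3$-equivariant biholomorphism
$\widetilde\calM_R\to\calM_R^\sfl$ over the base under which
$\Omega=\Omega_\sfl$ and
\begin{equation}\label{eq:expansion}
 \begin{gathered}
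 \omega_1=\omega_\sfl+\frac1{\pi\ii}\,\partial\bar\partial\calK
 +O(e^{-4|\lambda|}),\\
 \calK=\sum_{|\gamma|\in\{1,\sqrt3\}}\ \sum_{\mu\in\chi_\gamma}
 e^{\ii(\theta_\gamma+\theta_\mu)}K_0\bigl(2|Z_\gamma+Z_\mu|\bigr).
 \end{gathered}
\end{equation}
Here $\mu$ runs over the monomials of $\chi_\gamma$ with multiplicity. The
error bound holds for derivatives of every order, uniformly for all weights
and bounded residues. In particular
$g_{L^2}-g_\sfl=O(|\lambda|^{-1/2}e^{-2|\lambda|})$.

If $m=0$, the maximum of $|g_{L^2}-g_\sfl|$ over a fiber is comparable to
$|\lambda|^{-1/2}e^{-2|\lambda|}$ when $\chi_{27}(\bs)\ne0$. It is
comparable to $|\lambda|^{-1/2}e^{-2\sqrt3|\lambda|}$ when
$\chi_{27}(\bs)=0$ and $\chi_{78}(\bs)\ne-3$.
\end{thm}

The family of \cite{Cao26a} falls under the second case. We use the notation
of \cite[Theorem~1.3 and Proposition~6.4]{Cao26a}: $\Psi_\delta$ is the
spectral chart, $g_{\mathcal C}$ and $\omega_{\mathcal C}$ belong to the
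flat model, $\theta_A,\theta_B$ are the fiber angles, and $r=R_{\mathrm{ALG}}$.

\begin{cor}\label{cor:cao}
Let $\varkappa=\sqrt2\cdot3^{1/4}$. Uniformly for $0<\delta<1/3$, and with
all derivatives,
\begin{align*}
 \Psi_\delta^*\omega_1-\omega_{\mathcal C}
 =\frac{8\sin^2\pi\delta}{\pi\ii}\,\partial\bar\partial\Bigl[
 K_0(\varkappa r)\bigl(&\cos(\theta_A-\theta_B)+\cos(2\theta_A+\theta_B)\\
 &+\cos(\theta_A+2\theta_B)\bigr)\Bigr]+O(e^{-4r/\varkappa}).
\end{align*}
Hence $\Psi_\delta^*g_{L^2}-g_{\mathcal C}$ has exact order
$r^{-1/2}e^{-\varkappa r}$.
\end{cor}

We do not treat types $E_7$ and $E_8$, or the compact part of $\calM$. Our
indices are defined by wall-crossing. The lightest ones agree with the
representation $\mathbf{27}$ that Hollands--Neitzke found using spectral
networks \cite{HN17}, but we do not prove that the two definitions agree in
general.

Section~\ref{sec:prelim} recalls the flat connections and their traces.
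Section~\ref{sec:charts} studies the character variety at infinity and proves
Theorem~\ref{thm:walls}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:twistor}, and its consequences in
Section~\ref{sec:comparison}.

\section{Preliminaries}\label{sec:prelim}

This section fixes normalizations and states the results that we quote.

\subsection{Harmonic metrics and the Hitchin metric}

We use the gauge-theoretic construction of $\calM$ \cite{Kon93,BB04},
normalized as in \cite{Cao26a}. A point $(E,\Phi)$ has an adapted harmonic
metric $h$, with Chern connection $D_h$. Tangent vectors are harmonic pairs
$(b,\varphi)$ of types $(0,1)$ and $(1,0)$. The metric $g_{L^2}$ is the real
part of
$2\ii\int\tr(\varphi_1\wedge\varphi_2^\dagger-b_1\wedge b_2^\dagger)$, and
$\Omega=2\int\tr(\varphi_1\wedge b_2-\varphi_2\wedge b_1)$.

The connections $\nabla^\zeta=\zeta^{-1}\Phi+D_h+\zeta\Phi^\dagger$ are
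flat. Let $I_\zeta$ be the complex structure on $\calM$ for which the
variation
$\dot\nabla^\zeta=\zeta^{-1}\varphi+b-b^\dagger+\zeta\varphi^\dagger$ is
complex linear. Its $(2,0)$-forms are spanned by
\begin{equation}\label{eq:varpi}
 \varpi(\zeta)=\int\tr(\dot\nabla_1^\zeta\wedge\dot\nabla_2^\zeta)
 =\frac1{2\zeta}\Omega-\omega_1-\frac\zeta2\bar\Omega.
\end{equation}
Traces of the monodromy of $\nabla^\zeta$ are smooth on
$\calM\times\C^\times$, holomorphic in $\zeta$, and $I_\zeta$-holomorphic on
$\calM$. The connection $\nabla^{-1/\bar\zeta}$ is the conjugate dual of
$\nabla^\zeta$.

By Simpson's correspondence \cite{Sim90}, the local monodromies have
eigenvalues \eqref{eq:eigen}. This holds for $|\zeta|=1$, and hence for all
$\zeta$. At $\zeta=1$ the three eigenvalues at each puncture have distinct
arguments, so the filtrations of the local system are determined by its
monodromy. Therefore \emph{a point of $\calM$ is determined by the monodromy
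of $\nabla^1$}.

We need the following case of the estimates in \cite[Section~2]{Moc16}.

\begin{prop}[Mochizuki]\label{prop:decoupling}
Consider a rank-three harmonic bundle on a disc, with Higgs field $f\,dw$.
Suppose that $|\lambda|\ge1$ and that $f$ has one eigenvalue within
$|\lambda|/100$ of each $\omega^j\lambda$. On a smaller concentric disc, the
eigenprojections satisfy
$|\pi_j-\pi_j^\dagger|+|D_h\pi_j|\le Ce^{-c|\lambda|}$, where $C,c>0$ depend
only on the discs.
\end{prop}

\subsection{Spectral curves and their periods}

The characteristic polynomial of $\Phi$ is
$\eta^3+\varphi_2\eta+\varphi_3+t\,d\xi^3/(\xi^2(\xi-1)^2)$. Here $\xi$ is
the coordinate on $\mathbb P^1$, and $\varphi_2,\varphi_3$ are fixed
differentials that vanish when $m=0$. For large $|t|$ the spectral curve
$\Sigma_t$ is smooth of genus one, and $t$ is a proper submersion with fiber
$\operatorname{Pic}^3(\Sigma_t)$ \cite{BNR89}, \cite[Section~1.1]{Cao26b}.

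Let $Y\dg\subset Y$ be the complement of the ramification points. We define
$\lambda$ by requiring that the last term of the characteristic polynomial
pull back to $-\lambda^3dw^3$. On compact subsets of $Y\dg$ the eigenforms
are then
$$
 \eta_j=(\omega^j\lambda+O(|\lambda|^{-1}))\,dw.
$$
The period of $\eta_0$ around a ramification point is a period of $\tr\Phi$,
so it vanishes. Thus $Z_\gamma=\oint_\gamma\eta_0$ depends only on
$\gamma\in H_1(Y,\Z)=\Lambda$, and $\oint_\gamma\eta_j=Z_{\omega^j\gamma}$.
The form $\eta_0$ embeds the complement of three discs in $Y$ into
$\Sigma_t$, and so identifies $\Lambda$ with $H_1(\Sigma_t,\Z)$.

Let $\beta$ be a closed form on $\Sigma_t$, Poincar\'e dual to $\gamma$ and
supported near a loop. Twisting the spectral line bundle by
$d+2\pi\ii s\beta$, for $0\le s\le1$, gives a closed curve in the Hitchin
fiber. The integral of $\iota_{\partial_\lambda}\Omega$ over this curve is
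$2\int_{\Sigma_t}\partial_\lambda\eta\wedge2\pi\ii\beta$. Hence
\begin{equation}\label{eq:lattice}
 \{\text{periods of }\iota_{\partial_\lambda}\Omega\text{ on a fiber}\}
 =\{4\pi\ii\,\partial_\lambda Z_\gamma:\gamma\in\Lambda\}.
\end{equation}

\subsection{The character variety}

Let $A,B,C$ be the monodromies around $0,1,\infty$, with $ABC=1$ and
eigenvalues $\bs$. Put
$$
 x=\tr(AB^{-1})-\ta\tb^*,\qquad y=\tr(A^{-1}B)-\ta^*\tb,
$$
and let $z,z'$ be the traces of the commutator of $A,B$ and of its inverse,
in an order fixed below. By Lawton \cite[Section~4]{Law07}, the semisimple
representations with eigenvalues $\bs$ correspond bijectively to the points
of a surface
\begin{equation}\label{eq:cubic}
 U_\bs:\qquad z+z'=xy+k_0,\qquad zz'=x^3+y^3+Q(x,y).
\end{equation}
Here $\deg Q\le2$, and $k_0$ and the coefficients of $Q$ are Laurent
polynomials in $\bs$. We need only this shape of the equations; see also
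\cite{EOR07}.

The preimage of $D$ in $\C_w$ is the triangular lattice
$(1-\omega)^{-1}\Lambda$. Its edges lie over the three real intervals with
endpoints in $D$, which we number $1,2,3$. Consider straight lines that miss
this lattice.
\begin{itemize}
\item A line perpendicular to an edge closes up in $Y$ with length $1$. Up
to renumbering, it crosses the intervals in the order $1,2,3,2$. These lines
give the figure-eight loops $AB^{-1},BC^{-1},CA^{-1}$ and their inverses.
\item A line parallel to an edge closes up with length $\sqrt3$. Up to
orientation, it crosses the intervals in the order $1,2,3,1,2,3$. It gives
the commutator $(ACB)^{\pm1}$.
\end{itemize}
We can therefore choose $w$, and the order of $z,z'$, so that the following
holds. Up to the constants subtracted above, each $F\in\{x,y,z,z'\}$ is the
trace of parallel transport along a straight loop in $Y\dg$ of class
$\gamma_F$, where
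$$
 \gamma_x=1,\qquad\gamma_y=-1,\qquad
 \gamma_z=2+\omega,\qquad\gamma_{z'}=-2-\omega.
$$

\section{Charts at infinity}\label{sec:charts}

We construct distinguished Darboux coordinates near infinity in $U_\bs$. The
wall functions are the transition functions between them. Directions are
written in degrees. A direction is \emph{rational} if it contains a nonzero
vector of $\Lambda$, and $e_\phi$ is then the primitive such vector.

\subsection{Charts and transition maps}

For $X\in\Hom(\Lambda,\C^\times)$, define $n\in\C$ by
$\log|X_\gamma|=-\Re(\gamma\bar n)$, and put $N=|n|$. Let
$$
 \calT(\phi,\epsilon)=\bigl\{(X,\bs):N>1/\epsilon,\ |\arg n-\phi|<\epsilon,\
 \bigl\|\log|\bs|\bigr\|<\epsilon N\bigr\}.
$$
A \emph{function at $\phi$} is a holomorphic function on some
$\calT(\phi,\epsilon)$. A \emph{function on an arc} is a compatible family
of these. Since the domains are Reinhardt, a function on an arc has a single
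Laurent series $\sum F_{\gamma,\mu}\bs^\mu X_\gamma$.

Call $F$ \emph{small at $\phi$} if $F=O(e^{-cN})$ on some
$\calT(\phi,\epsilon)$, with $c>0$. By Cauchy's estimates, this means that
for some $c,C>0$ all nonzero coefficients satisfy
\begin{equation}\label{eq:small}
 \gamma\ne0,\qquad\Re(\gamma e^{-\ii\phi})\ge c(|\gamma|+|\mu|),\qquad
 |F_{\gamma,\mu}|\le C^{|\gamma|}.
\end{equation}
We write $F\sim X_\delta$ if $F/X_\delta-1$ is small.

Let $\calG_\phi$ be the group of maps $g(X,\bs)=(Xe^{u(X,\bs)},\bs)$, where
$u$ takes values in $\Hom(\Lambda,\C)$ and is small at $\phi$. We say that
$g$ is \emph{supported} in an arc if the arc contains $\arg\gamma$ for every
$\gamma$ occurring in $u$. The maps supported in a fixed arc shorter than
$180\dg$ form a subgroup. By \eqref{eq:small}, a map supported in a closed
arc lies in $\calG_{\phi'}$ whenever $\phi'$ is less than $90\dg$ from every
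point of that arc. We call $g$ \emph{symplectic} if it preserves
$d\log X_1\wedge d\log X_\omega$ for fixed $\bs$, and \emph{integral} if
each $e^{u_\delta}$ has integer coefficients.

For $F\in\{x,y,z,z'\}$, let $\Delta_F$ be the triangle with vertices
$-\omega^j\gamma_F$. Let $H_F(\phi)$ be the maximum of
$-\Re(\delta e^{-\ii\phi})$ over its vertices $\delta$. A vertex attaining
the maximum is \emph{dominant}. It is unique when $\phi\notin30\dg\Z$.

\begin{defn}
A \emph{chart} on an arc $J$ is a solution $\Psi=(x,y,z,z')$ of
\eqref{eq:cubic} in functions on $J$ with the following property. At every
$\phi\in J\setminus30\dg\Z$, each component $F$ satisfies $F\sim X_\delta$,
where $\delta$ is the dominant vertex of $\Delta_F$. A chart on a closed arc
means a chart on a neighborhood of it.
\end{defn}

Criterion \eqref{eq:small} has three consequences for a chart on an open arc
$J$. First, every exponent $\gamma$ of $F$ satisfies
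\begin{equation}\label{eq:newton}
 -\Re(\gamma e^{-\ii\phi})\le H_F(\phi)\qquad(\phi\in J).
\end{equation}
Second, a vertex that is dominant on a subarc has coefficient one. Third,
$F\sim X_\delta$ wherever $\delta$ is the only dominant vertex. At the
remaining directions, logarithmic convexity of Laurent series gives
$|F|\le e^{(H_F(\phi)+o(1))N}$ on $\calT(\phi,\epsilon)$ as $\epsilon\to0$.

Rotation by $60\dg$ exchanges the roles of $(x,z)$ and $(y,z')$, and the
rotates of the arc $(-30\dg,60\dg)$ cover the circle. So it suffices to state
part (a) of the next lemma for this arc.

\begin{lem}\label{lem:charts}
\textup{(a)} Let $-30\dg<\phi<60\dg$ and $(X,\bs)\in\calT(\phi,\epsilon)$,
with $\epsilon$ small. At most one point of $U_\bs$ has $x=X_{-e_0}$,
$z=X_{-e_{30}}$ and $|y|\le e^{(H_y(\phi)+\epsilon)N}$.

\textup{(b)} Any two charts at $\phi$ satisfy $\Psi'=\Psi g$ for a unique
$g\in\calG_\phi$.

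\textup{(c)} Suppose that $x,y$ satisfy the chart condition in a solution of
\eqref{eq:cubic} on an arc. Then the solution is a chart, possibly after
$z$ and $z'$ are exchanged.
\end{lem}

\begin{proof}
(a) On this arc we have $H_x=\cos\phi$, $H_z=\sqrt3\cos(\phi-30\dg)$ and
$H_y=\cos(|\phi|-60\dg)$. Thus $H_z>0$, $H_y>0$ and $H_x+H_z>2H_y$.
Eliminate $z'$ from \eqref{eq:cubic} and subtract the equations for two
distinct roots $y_1,y_2$. This gives
$$
 xz=y_1^2+y_1y_2+y_2^2+O\bigl(e^{C\epsilon N}(1+|x|+|y_1|+|y_2|)\bigr),
$$
which contradicts those inequalities.

(b) The vectors $e_0,e_{30}$ form a basis of $\Lambda$. So the components
$(x,z)$ of $\Psi$ define an element $g_\Psi\in\calG_\phi$. The charts
$\Psi g_\Psi^{-1}$ and $\Psi'g_{\Psi'}^{-1}$ coincide by (a).

(c) On $(0\dg,30\dg)$ we have $z+z'\sim xy$ and $zz'\sim x^3$, while
$x/y^2$ is small. The two roots are therefore asymptotic to
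$xy\sim X_{-e_{30}}$ and $x^2/y\sim X_{-e_{-30}}$, as required. The other
arcs of length $30\dg$ follow by symmetry.

It remains to see that a correct labeling stays correct across $0\dg$ and
$30\dg$. A switch at $0\dg$ would make one function asymptotic to the smaller
of $X_{-e_{30}}$ and $X_{-e_{-30}}$ on both sides. A switch at $30\dg$ would
make one function asymptotic to $X_{-e_{30}}$ on one side and to a smaller
monomial on the other. In either case its Laurent series would contain a term
larger than its leading term, contrary to \eqref{eq:small}.
\end{proof}

\subsection{A toric model}

We write down a toric model of $U_\bs$, in the sense of
Gross--Hacking--Keel \cite{GHK15}. With $\Pi=(p+a_1)(p+a_2)$, put
$$
 A=\begin{pmatrix}a_0&A_{12}&A_{13}\\0&p+a_1+a_2&\Pi/q\\0&-q&-p\end{pmatrix},
 \qquad
 B=\begin{pmatrix}0&1&-\tb^*\\0&0&1\\1&0&\tb\end{pmatrix},
$$
where $A_{13}=\tc^*+\tb p+q$ and
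$A_{12}=a_0\tb^*+(\tc+qA_{13}+a_0\Pi/q)/p$. These two entries are chosen so
that $\tr AB=\tc^*$ and $\tr(AB)^{-1}=\tc$. Hence $A$, $B$ and $(AB)^{-1}$
have eigenvalues $\bs$. Multiplying out gives
\begin{align}
 x&=\frac{1+p^3+q^3+\ta p^2+\ta^*p+\tb^*p^2q+\tb pq^2+\tc^*q^2+\tc q}{pq},
 \label{eq:x}\\
 y&=\frac{(a_0p+a_0^{-1})x+k_1p+k_2}{q}
   -\frac{(a_0-a_1)(a_0-a_2)\Pi}{q^2}-a_0^{-1}\tb-a_0\tc^*,\label{eq:y}
\end{align}
with $k_1=\tc+\tb^*(a_0a_1+a_0a_2-a_0^{-1})$ and
$k_2=\tb^*+\tc(a_1+a_2-a_0)$.

\begin{prop}\label{prop:toric}
Let $r_j=15\dg+30\dg j$. There are charts $\Xi_j$ on the arcs
$[r_{j-1},r_j]$, of period $12$ in $j$, whose transition maps
$g_j=\Xi_{j+1}^{-1}\Xi_j$ are symplectic, integral, and supported within
$75\dg$ of $r_j$.
\end{prop}

\begin{proof}
On three consecutive arcs we use the coordinates below. The leading terms of
$x$ and $y$ are read off from \eqref{eq:x} and \eqref{eq:y}.
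$$
\begin{array}{c|c|c|c|c}
 \text{arc}&(X_1,X_\omega)&\text{small}&x\sim&y\sim\\\hline
 (-30\dg,30\dg)&(p/q^2,\ a_0q)&1/q,\ p/q&q^2/p&a_0q\text{ or }q/(a_0p)\\
 (30\dg,60\dg)&(pq,\ a_0q)&p,\ q&1/(pq)&1/(a_0pq^2)\\
 (60\dg,90\dg)&(q/(a_0p),\ q/p^2)&1/p,\ q/p&p^2/q&a_0p^3/q^2
\end{array}
$$
The two alternatives in the first row hold for $\phi<0\dg$ and $\phi>0\dg$
respectively. Every entry is the monomial required of a chart. We repeat the
table by rotation through $120\dg$. For example, on $(90\dg,150\dg)$ we take
$(X_1,X_\omega)=(q/(a_0p),\ p/q^2)$.

Near each of the three endpoints $v$ we use other coordinates $X^v$:
$$
\begin{array}{c|c|c|c}
 v&(X^v_1,X^v_\omega)&\beta&\bs^\mu\\\hline
 30\dg&\bigl(pq/\prod_j(1+c_jq),\ a_0q\bigr)&\omega&c_0/a_0,\ c_1/a_0,\ c_2/a_0\\
 60\dg&\bigl(pq/(a_0\Pi),\ q/\Pi\bigr)&\omega-1&a_1/a_0,\ a_2/a_0\\
 90\dg&\bigl(q/(a_0p),\ pq/\prod_j(q+b_jp)\bigr)&-1&b_0/a_0,\ b_1/a_0,\ b_2/a_0
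\end{array}
$$
The last two columns specify the eight binomials $1+\bs^\mu X_\beta$. Define
$$
 K_v^\pm:\ X_\delta\longmapsto X_\delta
 \prod_\mu\bigl(1+\bs^{\pm\mu}X_{\pm\beta}\bigr)^{\pm\langle\delta,\beta\rangle}.
$$
Comparing the two tables shows that $K_v^-$ carries the coordinates on the
arc before $v$ to $X^v$, and that $K_v^+$ carries $X^v$ to the coordinates on
the arc after $v$. These maps are symplectic and integral, and $K_v^\pm$ is
supported in the direction $v\pm90\dg$. So $x$ and $y$ satisfy the chart
condition in the coordinates $X^v$ on both sides of $v$.

We claim that $x$ and $y$ are Laurent polynomials in $X^v$.
\begin{itemize}
\item For $v=30\dg$, the functions $q^{\pm1}$, $p$ and $\prod(1+c_jq)/p$ are
Laurent polynomials. Now use \eqref{eq:x} and \eqref{eq:y}.
\item For $v=60\dg$, so are $p^{\pm1}$, $q$ and $\Pi/q$, and hence all the
entries of $A$.
\item For $v=90\dg$, so are $(p/q)^{\pm1}$, $1/q$ and
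$\prod(q+b_jp)/(pq)$. Again use \eqref{eq:x} and \eqref{eq:y}.
\end{itemize}
The traces $z,z'$ are rational in $X^v$, and by \eqref{eq:cubic} they are
integral over the ring of Laurent polynomials. So they too are Laurent
polynomials.

By Lemma~\ref{lem:charts}(c), one labeling of $z,z'$ makes all these
coordinate systems into charts. On the arc centered at $0\dg$ use the first
row of the first table. On the arcs centered at $30\dg,60\dg,90\dg$ use
$X^v$, and continue by rotation. The transitions at
$15\dg,45\dg,75\dg,105\dg$ are
$$
 K_{30}^-,\qquad K_{60}^-K_{30}^+,\qquad K_{90}^-K_{60}^+,\qquad K_{90}^+,
$$
and they have the stated supports.
\end{proof}

\subsection{Canonical charts and wall functions}

We now move each monomial of the transition maps to its own direction. The
tool is a convergent form of the factorization in \cite{KS08}. General
results of this kind are in \cite{KS20}.

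\begin{lem}\label{lem:factor}
Let $g$ be symplectic, integral, and supported in a closed arc $\sigma$
shorter than $180\dg$. For $\phi\in\sigma$ there is a factorization
$g=g^+g^-$ into symplectic integral maps, with $g^-$ supported in
$\sigma\cap\{<\phi\}$ and $g^+$ in $\sigma\cap\{\ge\phi\}$. The factors obey
bounds $|\mu|\le C|\gamma|$ and $|u_{\gamma,\mu}|\le C^{|\gamma|}$, with $C$
independent of $\phi$.
\end{lem}

\begin{proof}
Write $g=Xe^u$. Choose a linear function $l$ with $l(\gamma)\ge|\gamma|$ on
the cone over $\sigma$. Consider the series with exponents in this cone and
$|\mu|\le Cl(\gamma)$. They form a Banach algebra for the norm
$\sum|F_{\gamma,\mu}|e^{-Ll(\gamma)}$. Let $P_\pm$ be the projections onto
the two parts of $\sigma$; they have norm at most one.

For $L$ large, independently of $\phi$, the map $k\mapsto-P_-[u(Xe^k)]$ is a
contraction of the unit ball. Let $k$ be its fixed point, and put
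$(g^-)^{-1}=Xe^k$. Then $g^+=g\,(g^-)^{-1}=X\exp P_+[u(Xe^k)]$. This gives
the factorization and the bounds.

Since $g$ is symplectic, $g^+$ and $(g^-)^{-1}$ have the same Jacobian in
logarithmic coordinates. Their supports lie in disjoint convex cones, so this
Jacobian is $1$. For the same reason, the factorization is unique among
formal series. A formal factorization can also be built by induction on
$l(\gamma)$, assigning each monomial of the lowest-order error to its side.
That procedure uses only integers, so the factors are integral.
\end{proof}

\begin{prop}\label{prop:canonical}
For every irrational $\phi$ there is exactly one chart $\Psi_\phi$ on
$(\phi-90\dg,\phi+90\dg)$. For $0<\phi'-\phi\le30\dg$, the map
$S_{\phi\phi'}=\Psi_{\phi'}^{-1}\Psi_\phi$ is symplectic, integral, and
supported in $[\phi,\phi']$. It obeys the bounds of Lemma~\ref{lem:factor}
uniformly in $\phi,\phi'$.
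\end{prop}

\begin{proof}
By Lemma~\ref{lem:charts}(b), two charts on the half circle differ by a map
that is small at each of its directions. By \eqref{eq:small}, such a map is
supported in the single direction $\phi$. Since $\phi$ is irrational, it is
the identity.

For existence, suppose we have charts $\Xi_j$ on consecutive arcs
$[r_{j-1},r_j]$ of length $30\dg$, with $g_j$ supported within $d$ of $r_j$,
where $30\dg\le d<90\dg$. Factor $g_j=g_j^+g_j^-$ at $r_j$. Then
$$
 \Xi_j'=\Xi_j(g_j^-)^{-1}=\Xi_{j+1}g_j^+
$$
is a chart on $[r_j-15\dg,r_j+15\dg]$; the first expression defines it on the
left half and the second on the right half. The new transition at
$r_j+15\dg$ is $g_{j+1}^-g_j^+$, which is supported within $d-15\dg$ of that
direction. Starting from Proposition~\ref{prop:toric}, four such steps reduce
$d$ from $75\dg$ to $15\dg$. We keep the notation $\Xi_j,g_j,r_j$ for the
result.

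Given an irrational $\phi$ with $|\phi-r_j|<15\dg$, factor $g_j=g^+g^-$ at
$\phi$ and put
\begin{equation}\label{eq:canonical}
 \Psi_\phi=\Xi_j(g^-)^{-1}=\Xi_{j+1}g^+\qquad\text{on }[r_{j-1},r_{j+1}].
\end{equation}
For $k>j$, continue it over $[r_k,r_{k+1}]$ as
$\Xi_{k+1}g_k\cdots g_{j+1}g^+$. The product is supported in
$[\phi,r_k+15\dg]$, so it is small at every direction of $[r_k,r_{k+1}]$
below $\phi+90\dg$. The continuation to the left is symmetric.

If $\phi$ and $\phi'$ have the same index $j$, then
$S_{\phi\phi'}=g^-_{\phi'}(g^-_\phi)^{-1}=(g^+_{\phi'})^{-1}g^+_\phi$. These
two expressions bound the support from above and from below. If the indices
are adjacent, then $S_{\phi\phi'}=g^-_{\phi'}g^+_\phi$. The remaining
assertions follow from Lemma~\ref{lem:factor}.
\end{proof}

If $[\phi,\phi']$ contains the direction of no lattice vector of length at
most $n$, then $S_{\phi\phi'}$ involves only exponents longer than $n$. With
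the uniform bounds, this shows that the one-sided limits $\Psi_{\phi\pm}$
exist at every rational $\phi$, with the same bounds. We call irrational
directions and these symbols $\phi\pm$ \emph{cuts}.

Let $\gamma=e_\phi$. The transition from $\Psi_{\phi-}$ to $\Psi_{\phi+}$ has
the form $Xe^{u(X_\gamma,\bs)}$. Its Jacobian is
$1+X_\gamma\,\partial u_\gamma/\partial X_\gamma$, so $u_\gamma=0$. It can
therefore be written as
\begin{equation}\label{eq:jump}
 X^+_\delta=X^-_\delta\,f_\gamma(X_\gamma;\bs)^{\langle\delta,\gamma\rangle}.
\end{equation}
This defines the wall function $f_\gamma$.

Uniqueness gives the canonical charts two symmetries. They are permuted by
rotation through $120\dg$. Also, passing to the conjugate dual representation
maps $U_\bs$ to $U_{\bar\bs^{-1}}$ by
$\rho(x,y,z,z')=(\bar y,\bar x,\bar z',\bar z)$. With
$\iota(X,\bs)=(\bar X^{-1},\bar\bs^{-1})$, the map $\rho\Psi_\phi\iota$ is a
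chart on the opposite half circle. Hence
\begin{equation}\label{eq:reality}
 \Psi_{\phi+180\dg}=\rho\,\Psi_\phi\,\iota.
\end{equation}

\subsection{The first coefficients}

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
Proposition~\ref{prop:canonical} gives the integrality and the bounds. The
two symmetries give the relations among the $f_\gamma$. To prove
\eqref{eq:characters} we use the invariance of constant terms under
wall-crossing, which is familiar from the theory of mutations \cite{ACGK12}.

The constant term $\CT(F)$ of a Laurent series in $X$ is the integral of
$(2\pi\ii)^{-2}F\,d\log X_1\wedge d\log X_\omega$ over a compact torus. It is
unchanged by symplectic elements of $\calG_\phi$ and by unimodular monomial
substitutions. So $\CT(x^n)$ is the same in every canonical chart as in the
variables $p,q$. From \eqref{eq:x},
\begin{equation}\label{eq:CT}
 \begin{gathered}
 \CT(x)=0,\qquad\CT(x^2)=2(\ta^*\tb+\tb^*\tc+\tc^*\ta),\\
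 \CT(x^3)=6(1+\ta\ta^*+\tb\tb^*+\tc\tc^*+\ta\tb\tc+\ta^*\tb^*\tc^*).
 \end{gathered}
\end{equation}

By \eqref{eq:newton}, the exponents of $x$ in the chart $\Psi_\phi$ lie in
$\Delta_x+\R_{\ge0}e^{\ii\phi}$. The vertices of $\Delta_x$ are
$e_{60},e_{180},e_{300}$. Given a primitive $\gamma$, let $x^\pm$ be the
series for $x$ in the charts $\Psi_{\arg\gamma\pm}$. Sort their exponents
$\delta$ into rows according to the value of $\langle\gamma,\delta\rangle$.
By \eqref{eq:jump}, row $k$ of $x^+$ is $f_\gamma^k$ times row $k$ of $x^-$.

Take $\gamma=e_{60}$. Only the rows $1,0,-1$ occur. Row $1$ of $x^-$ is
$X_{e_{180}}$, row $-1$ of $x^+$ is $X_{e_{300}}$, and row $0$ is a power
series in $X_\gamma$. That power series has no constant term, by
\eqref{eq:CT}. Since $e_{180}+e_{300}=-\gamma$, computing with $x^+$ gives
$$
 \CT(x^2)=2\CT(X_{-\gamma}f_\gamma)=2\chi_\gamma.
$$
As $e_{60}=-\omega^2$, the symmetries give the formula for $\chi_1$.

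Take $\gamma=e_{30}$ and $\delta=e_{180}$. The vertices of $\Delta_x$ are
$\delta$, $\delta+\gamma$ and $-2\delta-\gamma$, and only the rows
$1,0,-1,-2$ occur. Row $1$ of $x^-$ is $X_\delta(1+X_\gamma)$, and row $-2$
of $x^+$ is $X_{-2\delta-\gamma}$. In $x^+$, the exponents in row $0$ lie in
$\Z_{>0}\gamma$, and those in rows $\pm1$ lie in $\pm\delta+\Z_{\ge0}\gamma$.
So only products from the rows $1,1,-2$ contribute to $\CT(x^3)$, and
$$
 \CT(x^3)=3\CT\bigl(X_{-\gamma}(1+X_\gamma)^2f_\gamma^2\bigr)=6(1+\chi_\gamma).
$$
The symmetries extend this to all six vectors of length $\sqrt3$.
\end{proof}

\section{Twistor lines and the integral equation}\label{sec:twistor}

We express the curve $\zeta\mapsto(x,y,z,z')(\nabla^\zeta)$ in the canonical
charts and show that it solves \eqref{eq:tba}. Define the direction
$\phi(\zeta)$ by $\zeta\in-\lambda e^{\ii\phi(\zeta)}\R_{>0}$, so that
$\ell_\gamma$ has direction $\arg\gamma$. In this section
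$N=|\lambda|(|\zeta|+|\zeta|^{-1})$. Terms $o(1)$ tend to zero as
$|\lambda|\to\infty$, uniformly in $\zeta$, in the point of the fiber, in the
weights, and in bounded residues. We have
\begin{equation}\label{eq:sizes}
 \log|\calX_\gamma^\sfl|=-N\bigl(\Re(\gamma e^{-\ii\phi(\zeta)})+o(1)|\gamma|\bigr),
 \qquad\bigl\|\log|\bs(\zeta)|\bigr\|\le CN/|\lambda|.
\end{equation}

\subsection{Solving the integral equation}

\begin{lem}\label{lem:solve}
For large $R$, the system \eqref{eq:tba} has a unique continuous solution
with $|v_\gamma|\le|\gamma|$. It satisfies
$v_\gamma=O(|\gamma|e^{-2|\lambda|})$, and $\Upsilon,W$ are real analytic on
$\calM_R^\sfl$.
\end{lem}

\begin{proof}
Let $\zeta\in\ell_\delta$ and $\zeta'\in\ell_\gamma$, and let $\vartheta$ be
the angle between the two rays. Then
$|\zeta'-\zeta|\ge(|\zeta|+|\zeta'|)\sin(\vartheta/2)$ and
$|\langle\delta,\gamma\rangle|=\frac2{\sqrt3}|\delta||\gamma|\sin\vartheta$.
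Hence
$$
 \Bigl|\langle\delta,\gamma\rangle\frac{\zeta'+\zeta}{\zeta'-\zeta}\Bigr|
 \le3|\delta||\gamma|.
$$
By Theorem~\ref{thm:walls}, both $L_\gamma$ and its derivative with respect
to $v_\gamma$ are bounded on $\ell_\gamma$ by
\begin{equation}\label{eq:Lbound}
 C\exp\bigl(-(|\lambda|-C)|\gamma|(|\zeta|+|\zeta|^{-1})\bigr).
\end{equation}
So \eqref{eq:tba} defines a map on the unit ball of the norm
$\sup|v_\gamma|/|\gamma|$ whose size and Lipschitz constant are
$O(e^{-2|\lambda|})$. It is therefore a contraction.

Now write $\lambda=re^{\ii\psi}$ and $\zeta=-e^{\ii\psi}\xi$, so that the
rays are fixed in the $\xi$-plane. The exponents of $\calX^\sfl$ and $\bs$
extend holomorphically in $(r,\psi,\theta)$ to the unit polydisc about any
real point, and \eqref{eq:Lbound} remains valid there. The fixed point is
holomorphic on that polydisc.
\end{proof}

\subsection{Asymptotics of the traces}

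\begin{lem}\label{lem:wkb}
Each $F\in\{x,y,z,z'\}$ satisfies
$|F(\nabla^\zeta)|\le e^{(H_F(\phi(\zeta))+o(1))N}$. Suppose that
$\phi(\zeta)$ ranges over a compact arc on which $\delta$ is the only
dominant vertex of $\Delta_F$. Then
$$
 F(\nabla^\zeta)=\kappa\exp(Z_\delta/\zeta+\zeta\bar Z_\delta)\,(1+o(1)),
$$
where $|\kappa|=1$ and $\kappa$ is independent of $\zeta$. On such an arc,
every derivative of $\log F$ along $\widetilde\calM_R$ is bounded by a power
of $|\zeta|+|\zeta|^{-1}$, locally uniformly on $\widetilde\calM_R$.
\end{lem}

\begin{proof}
Parametrize the straight loop of class $\gamma_F$ linearly by $[0,1]$. Along
it, choose eigenvectors $v_j$ of $\Phi$ that are parallel for the connections
$\pi_jD_h\pi_j$ and have unit length at $0$. By
Proposition~\ref{prop:decoupling}, this frame is unitary and $D_h$-parallel
up to $O(e^{-c|\lambda|})$. For $|\zeta|\le1$, parallel sections of
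$\nabla^\zeta$ therefore solve
$$
 \dot s=(\operatorname{diag}(\mu_j)+\mathcal E)s,\qquad
 \mu_j=-\zeta^{-1}\eta_j-\zeta\bar\eta_j,\qquad\mathcal E=o(1),
$$
where the $\eta_j$ are evaluated on the velocity vector. For $|\zeta|\ge1$
the same holds in the $h$-dual frame, which diagonalizes $\Phi^\dagger$. The
frame returns to itself multiplied by a diagonal matrix that is unitary up to
$o(1)$.

Because the loop is straight,
$\Re\mu_j=N(\Re(\omega^j\gamma_Fe^{-\ii\phi(\zeta)})+o(1))$ at every point of
it. Gronwall's inequality gives the upper bound.

Suppose that $\delta=-\omega^j\gamma_F$ is the only dominant vertex. Then
$\Re(\mu_j-\mu_k)\ge cN$ for $k\ne j$. After division by $\exp\int\mu_j$, the
diagonal propagator has norm at most one, and at time $1$ it is the $j$-th
coordinate projection up to $O(e^{-cN})$. By Duhamel's formula,
$\mathcal E$ changes it by $o(1)$. Since
$\int_0^1\mu_j=Z_\delta/\zeta+\zeta\bar Z_\delta$, the asymptotic formula
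follows. The constants subtracted in $x$ and $y$ are negligible, by
\eqref{eq:sizes} and $H_F\ge1/2$.

The same argument bounds the propagator over any subinterval by
$C|\exp\int\mu_j|$. In a smooth local gauge, the derivatives of
$\nabla^\zeta$ along $\widetilde\calM_R$ are $O(|\zeta|+|\zeta|^{-1})$.
Differentiating the transport equation gives the last assertion.
\end{proof}

\subsection{The Riemann--Hilbert problem}

On a compact subarc of $(-30\dg,60\dg)$, define a point
$\calX^{\mathrm{ref}}(\zeta)$ of $\Hom(\Lambda,\C^\times)$ by
$\calX^{\mathrm{ref}}_{-e_0}=x(\nabla^\zeta)$ and
$\calX^{\mathrm{ref}}_{-e_{30}}=z(\nabla^\zeta)$. Proceed likewise on the
rotated arcs. By Lemma~\ref{lem:wkb} and \eqref{eq:sizes}, the pair
$(\calX^{\mathrm{ref}},\bs(\zeta))$ lies in $\calT(\phi(\zeta),\epsilon)$ for
any given $\epsilon$, once $R$ is large. For a chart $\Psi$, put
$\calX=g_\Psi^{-1}(\calX^{\mathrm{ref}})$, with $g_\Psi$ as in the proof of
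Lemma~\ref{lem:charts}(b). Part (a) of that lemma gives
$\Psi(\calX,\bs(\zeta))=(x,y,z,z')(\nabla^\zeta)$.

Apply this to the finitely many charts $\Xi_j$, and use \eqref{eq:canonical}
with its uniform bounds. For one value of $R$ and every cut $\phi$, we obtain
a holomorphic function $\calX^\phi$ on the sector
$|\phi(\zeta)-\phi|\le15\dg$ such that
\begin{equation}\label{eq:lift}
 \Psi_\phi(\calX^\phi(\zeta),\bs(\zeta))=(x,y,z,z')(\nabla^\zeta),
 \qquad\calX^{\phi'}=S_{\phi\phi'}(\calX^\phi).
\end{equation}
All transition maps are $o(1)$-close to the identity, so the phases $\kappa$
on the finitely many arcs are compatible up to $o(1)$. We can therefore
choose logarithms consistently around the circle, with
$$
 \log\calX^\phi_\delta=Z_\delta/\zeta+\zeta\bar Z_\delta+\nu^\phi_\delta,
 \qquad\nu_\delta^\phi=\ii\theta_\delta^0+o(1)|\delta|.
$$
Here $\theta^0$ is real and independent of $\zeta$ and $\phi$. The
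derivatives of $\nu^\phi$ along $\widetilde\calM_R$ obey the bounds of
Lemma~\ref{lem:wkb}.

\begin{prop}\label{prop:RH}
There is a smooth $\mu_3$-equivariant injection
$\Theta=(\lambda,\theta):\widetilde\calM_R\to\calM_R^\sfl$ with the following
properties. The functions $\calX_\gamma^{\arg\gamma\pm}|_{\ell_\gamma}$ are
the solution of \eqref{eq:tba} at $\Theta$. As $\zeta\to0$,
\begin{equation}\label{eq:zero}
 \log\calX^\phi_\delta=Z_\delta/\zeta+\ii\Upsilon_\delta+\zeta W_\delta+O(\zeta^2),
\end{equation}
and $\nu^\phi$ is bounded as $\zeta\to\infty$. Both statements remain true
after differentiation along $\widetilde\calM_R$.
\end{prop}

\begin{proof}
\emph{Finitely many rays.} Choose cuts $\phi_1<\dots<\phi_M$ around the
circle, with gaps below $15\dg$, and a ray $\rho_k$ between $\phi_k$ and
$\phi_{k+1}$. Let $\nu=\nu^{\phi_k}$ between $\rho_{k-1}$ and $\rho_k$. The
jump $J_k=\nu^{\phi_{k+1}}-\nu^{\phi_k}$ is holomorphic near $\rho_k$ and is
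$O(e^{-cN})$ there. Subtracting the Cauchy integrals of the jumps from $\nu$
leaves a holomorphic function on $\C^\times$. This function is bounded, as
one sees by rotating each contour slightly away from $\zeta$. So it is a
constant, which we call $\ii\theta$:
\begin{equation}\label{eq:cauchy}
 \nu(\zeta)=\ii\theta+\frac1{4\pi\ii}\sum_k\int_{\rho_k}
 \frac{\zeta'+\zeta}{\zeta'-\zeta}J_k(\zeta')\frac{d\zeta'}{\zeta'}.
\end{equation}

The kernel equals $1$ at $\zeta=0$ and $-1$ at $\zeta=\infty$. Hence
$2\ii\theta=\nu(0)+\nu(\infty)$, which does not depend on the cuts. By
\eqref{eq:reality} and \eqref{eq:lift},
$$
 \calX_\delta^{\phi+180\dg}(-1/\bar\zeta)=1\big/\overline{\calX_\delta^\phi(\zeta)}.
$$
Thus $\Re\nu(\infty)=-\Re\nu(0)$, and $\theta$ is real. The rotational
symmetry of the charts gives equivariance.

Locally on $\widetilde\calM_R$ the rays $\rho_k$ may be held fixed. All
derivatives of $J_k$ decay exponentially at both ends of $\rho_k$. So
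\eqref{eq:cauchy} shows that $\theta$ is smooth, and that $\nu$ has
expansions at $0$ and $\infty$ which may be differentiated.

\emph{Passage to all rays.} Take the cuts $\arg\gamma\pm$ for all primitive
$\gamma$ with $|\gamma|\le n$. Between the two cuts of $\gamma$ use the ray
$\ell_\gamma$. By \eqref{eq:jump}, the component $\calX_\gamma$ is continuous
across this ray, and the jump of $\nu_\delta$ is
$\langle\delta,\gamma\rangle L_\gamma$.

In each of the $O(n^2)$ remaining gaps use the bisecting ray. Its jump
involves only exponents longer than $n$, so it is $O(e^{-nN/2})$ by the
uniform bounds. Its angular distance from the rays $\ell_\gamma$ with
$|\gamma|\le n$ is at least $cn^{-2}$. Hence the gaps contribute
$O(n^4e^{-cn})$ to \eqref{eq:cauchy} at a point of a fixed ray $\ell_\delta$.
They contribute no more to the first two Taylor coefficients at $0$. Letting
$n\to\infty$ gives \eqref{eq:tba} and \eqref{eq:zero}. Since
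$\nu_\delta-\ii\theta_\delta=o(1)|\delta|$, we have the solution of
Lemma~\ref{lem:solve}.

\emph{Injectivity.} The same limit expresses every component of
$\calX^{0\dg+}$ on $\ell_1$ in terms of that solution, with the integral over
$\ell_1$ read as a boundary value. So $\Theta$ determines $(x,y,z,z')$ on
$\ell_1$ by \eqref{eq:lift}, and hence for all $\zeta$.

At $\zeta=1$, Lemma~\ref{lem:wkb} shows that $x$ or $y$ is large, while $\bs$
is bounded. For a reducible representation, $x$ and $y$ are bounded in terms
of $\bs$, because $\tr AB^{-1}=(\tr A\tr B-\tr AB)/\det B$ in rank two. So
the monodromy of $\nabla^1$ is irreducible and is determined by its traces.
It determines the point of $\calM$.
\end{proof}

\subsection{Identification of the Hitchin metric}

Put $\tau=dZ_\omega/dZ_1=\omega+o(1)$. Define real angles $\vartheta$ and a
complex function $\kappa$ on $\calM_R^\sfl$ by
\begin{equation}\label{eq:vartheta}
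 \Upsilon_1=\vartheta_1+\kappa,\qquad\Upsilon_\omega=\vartheta_\omega+\tau\kappa.
\end{equation}
By Lemma~\ref{lem:solve} and Cauchy's estimates,
$(\lambda,\theta)\mapsto(\lambda,\vartheta)$ is a diffeomorphism that is
exponentially close to the identity. The first form in \eqref{eq:exact}
equals
\begin{equation}\label{eq:Omega-sf}
 2\ii\,dZ_1\wedge d(\vartheta_\omega-\tau\vartheta_1),
\end{equation}
which is $\Omega_\sfl$ in the coordinates $(\lambda,\vartheta)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Lemma~\ref{lem:solve}. On $\widetilde\calM_R$
consider the form
$$
 \varpi'(\zeta)=d\log\calX_1^\phi\wedge d\log\calX_\omega^\phi.
$$
It does not depend on $\phi$, because the transition maps are symplectic and
$\bs(\zeta)$ is constant on $\calM$. So it is holomorphic in
$\zeta\in\C^\times$. Since $dZ_1\wedge dZ_\omega=0$,
Proposition~\ref{prop:RH} shows that it has at most simple poles at $0$ and
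$\infty$.

The $\calX_\delta^\phi(\zeta)$ are $I_\zeta$-holomorphic, so
$\varpi'(\zeta)=G\,\varpi(\zeta)$ for a function $G$. At each point of
$\widetilde\calM_R$, this function is holomorphic and bounded in $\zeta$,
hence independent of $\zeta$. Both forms are closed, so $dG\wedge\omega_1=0$,
and $G$ is constant. It is nonzero, because the holomorphic map
$\calX^\phi(1)$ determines the monodromy of $\nabla^1$ and is thus locally
injective.

Comparing \eqref{eq:varpi} with \eqref{eq:zero}, we find that the right-hand
sides of \eqref{eq:exact} pull back under $\Theta$ to $G\Omega$ and
$G\omega_1$. In particular, $\Theta$ is a local diffeomorphism. It is
injective and preserves the compact fibers, so it is a diffeomorphism.

It remains to show that $G=1$. By \eqref{eq:Omega-sf}, the function
$\vartheta_\omega-\tau\vartheta_1$ is a holomorphic coordinate on each fiber.
So $d\vartheta_1\wedge d\vartheta_\omega$ is positively oriented. The
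integral of $G\omega_1$ over a fiber is then $4\pi^2$, and $G>0$. By
\eqref{eq:Omega-sf} again, the periods of $G\,\iota_{\partial_\lambda}\Omega$
form the lattice \eqref{eq:lattice}. Multiplication by $G$ thus maps this
lattice onto itself, and $G=1$.
\end{proof}

\section{Comparison of the Hitchin and semi-flat metrics}\label{sec:comparison}

The expansion is the first iteration of \eqref{eq:tba}. Norms and derivatives
refer to the flat metric obtained by setting $Z_\gamma=\lambda\gamma$.

\subsection{The instanton expansion}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
We use the identification $(\lambda,\vartheta)$. By \eqref{eq:Omega-sf} it is
a biholomorphism under which $\Omega=\Omega_\sfl$. Write $\equiv$ for
equality up to $O(e^{-4|\lambda|})$. The estimates below hold on the
polydiscs used in Lemma~\ref{lem:solve}, and therefore hold with all
derivatives.

For $|\gamma|\in\{1,\sqrt3\}$, let $\calK_\gamma$ be the inner sum in
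\eqref{eq:expansion}. It may be evaluated at $\theta$ or at $\vartheta$, since
the difference is $\equiv0$. Rotating the contour of each monomial gives
$$
 \int_{\ell_\gamma}\chi_\gamma\calX^\sfl_\gamma\frac{d\zeta}\zeta=2\calK_\gamma,
 \qquad
 \int_{\ell_\gamma}\chi_\gamma\calX^\sfl_\gamma\frac{d\zeta}{\zeta^2}
 =2\,\partial_{Z_\gamma}\calK_\gamma.
$$
All other primitive vectors have length at least $\sqrt7>2$. For the twelve
short ones, replacing $L_\gamma$ by $\chi_\gamma\calX_\gamma^\sfl$ changes
the integrals by $O(e^{-4|\lambda|})$, by Lemma~\ref{lem:solve} and
\eqref{eq:Lbound}. With $W'=W-\bar Z$, we obtain
$$
 \Upsilon_\delta-\theta_\delta\equiv
 -\frac1{2\pi}\sum_\gamma\langle\delta,\gamma\rangle\calK_\gamma,\qquad
 W'_\delta\equiv\frac1{\pi\ii}\sum_\gamma\langle\delta,\gamma\rangle\,
 \partial_{Z_\gamma}\calK_\gamma.
$$
The first sum is imaginary, because $\calK_{-\gamma}=\overline{\calK_\gamma}$.
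Write $\gamma=k+l\omega$. From \eqref{eq:vartheta} we have
$\kappa\Im\tau=\Im\Upsilon_\omega-\bar\tau\Im\Upsilon_1$. Hence
$$
 \kappa\equiv\frac1{2\pi\ii\Im\tau}\sum_\gamma(k+l\bar\tau)\calK_\gamma,
 \qquad
 W'_\omega\,dZ_1-W'_1\,dZ_\omega\equiv
 -\frac1{\pi\ii}\sum_\gamma\partial_{Z_\gamma}\calK_\gamma\,dZ_\gamma.
$$
The form $\beta=d\vartheta_\omega-\tau\,d\vartheta_1$ has type $(1,0)$, and
$$
 (d\vartheta_\gamma)^{1,0}=-\frac{k+l\bar\tau}{2\ii\Im\tau}\,\beta.
$$
These identities combine to give
$$
 \kappa\beta+W'_\omega\,dZ_1-W'_1\,dZ_\omega\equiv-\frac1{\pi\ii}\,\partial\calK.
$$
On the other hand, \eqref{eq:exact} and \eqref{eq:vartheta} give
$$
 \omega_1-\omega_\sfl
 =d\bigl(\kappa\beta+W'_\omega\,dZ_1-W'_1\,dZ_\omega\bigr)
 +d\kappa\wedge d(\tau\kappa).
$$
The last term is $\equiv0$, and \eqref{eq:expansion} follows.

Both metrics are K\"ahler for the same complex structure. The general bound
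therefore follows from $|Z_\gamma+Z_\mu|=|\lambda||\gamma|+O(1)$ and the
asymptotics of $K_0$. If $m=0$, then
$\calK_\gamma=\chi_\gamma(\bs)e^{\ii\vartheta_\gamma}K_0(2|\lambda||\gamma|)$.
The coefficient of $d\lambda\wedge d\bar\lambda$ in
$\partial\bar\partial\calK$ is then $\sum|\gamma|^2\calK_\gamma$. Its Fourier
modes on a fiber are distinct, which gives the lower bounds.
\end{proof}

\subsection{ALG asymptotics}

\begin{proof}[Proof of Corollary~\ref{cor:cao}]
In this family $m=0$. The weights are $(-\frac13,0,\frac13)$ at $1$ and
$\infty$, and
$(-\frac13-\frac\delta3,-\frac\delta3,\frac13+\frac{2\delta}3)$ at $0$. Hence
$\tb=\tc=\tb^*=\tc^*=0$ and $\ta\ta^*=|e^{2\pi\ii\delta}-1|^2$. By
\eqref{eq:characters}, $\chi_\gamma=0$ for $|\gamma|=1$ and
$\chi_\gamma=4\sin^2\pi\delta$ for $|\gamma|=\sqrt3$.

We now compare coordinates. Relabel $\Lambda$ by a unit so that $1$ and
$\omega$ are the cycles $A$ and $B$ of \cite[Proposition~6.4]{Cao26a}. Then
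$\lambda$ is the special coordinate used there, $r=\varkappa|\lambda|$, and
$\Omega=2\ii\,d\lambda\wedge d(\theta_B-\omega\theta_A)$. By
\eqref{eq:Omega-sf}, the fiber coordinates $\theta_B-\omega\theta_A$ and
$\vartheta_\omega-\omega\vartheta_1$ differ by a holomorphic function of
$\lambda$.

Multiplying $\Phi$ by $e^{\ii s}$ only rotates $\lambda$ and $\zeta$, so it
leaves both fiber coordinates unchanged. Their difference is therefore
constant. By equivariance, it is a fixed point of $\mu_3$ on the torus.
Translation by such a point does not change $e^{\ii\vartheta_\gamma}$ for
$\gamma\in(1-\omega)\Lambda$.

The six vectors of length $\sqrt3$ are $\pm(1-\omega)$, $\pm(2+\omega)$ and
$\pm(1+2\omega)$, and they all lie in $(1-\omega)\Lambda$. Since
$2\sqrt3|\lambda|=\varkappa r$, formula \eqref{eq:expansion} becomes the
stated expansion.
\end{proof}

\end{document}
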